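\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\def\co{\colon\thinspace}
\def\Z{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Grig}{\mathfrak{G}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\llangle}{\langle\negthinspace\langle}
\newcommand{\rrangle}{\rangle\negthinspace\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\numberwithin{equation}{section}

\begin{document}
\title[Dehn filling and hyperbolic groups of slow growth]{Dehn filling in right-angled Coxeter groups, and hyperbolic groups of slow growth}
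\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Dehn filling theorem in which the subgroups being filled may overlap and commute with one another. If $W$ is an irreducible right-angled Coxeter group of rank at least three, then all of its proper special subgroups can be made finite at once, respecting the symmetries of the defining graph, so that the quotient is a non-elementary hyperbolic group.

We use this to show that the exponential growth rates of non-elementary hyperbolic groups have no uniform lower bound. For every $\epsilon>0$, some such group has a six-element generating set with growth rate less than $1+\epsilon$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $G$ be a group with a finite generating set $\Sigma$, and let $v_{G,\Sigma}(r)$ be the number of elements of word length at most $r$. The {\em growth rates} of $(G,\Sigma)$ and of $G$ are
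\[ e(G,\Sigma)=\lim_{r\to\infty}v_{G,\Sigma}(r)^{1/r}, \qquad e(G)=\inf_\Sigma e(G,\Sigma). \]
The group has {\em exponential growth} if $e(G,\Sigma)>1$, and {\em uniform exponential growth} if $e(G)>1$. Wilson \cite{Wilson} showed that these two conditions are different.

A word hyperbolic group is {\em non-elementary} if it is not virtually cyclic. Such a group has uniform exponential growth, by a theorem of Koubi \cite{Koubi}, and Fujiwara and Sela \cite{FS} proved that its set of growth rates is even well-ordered. The known lower bounds for $e(G)$ depend on the hyperbolicity constant of $G$ \cite{Koubi,AL,BF}. For amalgamated free products, on the other hand, there is an absolute bound: apart from the obvious exceptions they satisfy $e(G)\ge 2^{1/4}$ \cite{BH}. It is a well-known question whether a single constant $c>1$ satisfies $e(G)\geq c$ for {\em all} non-elementary hyperbolic groups (see, for example, \cite{BF,MO}).

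We do two things in this paper. In Part 1 we prove a Dehn filling theorem for right-angled Coxeter groups, which produces hyperbolic groups with very large finite groups of symmetries. In Part 2 we use these groups to answer the question above in the negative.

\subsection{Filling subgroups which overlap and commute}
Suppose that $G$ is hyperbolic relative to subgroups $P_1,\ldots,P_n$, and that $K_i\unlhd P_i$ are finite index subgroups without short nontrivial elements. The Dehn filling theorem of Groves and Manning \cite{GM} and Osin \cite{Osin} says that each $P_i/K_i$ embeds in $G/\llangle K_1,\ldots,K_n\rrangle$, and that this quotient is hyperbolic. The hypothesis forces distinct conjugates of the $P_i$ to have finite intersection.

We obtain the same conclusions for the special subgroups $W_T$ of a right-angled Coxeter group $W$. These may have infinite intersections, and two infinite special subgroups may commute. (Definitions are in Subsection \ref{ss:racg}.)

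\medskip

\noindent{\bf Theorem \ref{t:fill}}
{\em Let $W$ be an irreducible right-angled Coxeter group whose defining graph $L$ has vertex set $S$, with $|S|\ge 3$. Let $W'\le W$ have finite index. There are finite index subgroups $K_T\unlhd W_T$, one for each $T\subsetneq S$, whose normal closure $K$ lies in $W'$ and has the following properties.
\begin{enumerate}
\item Each natural map $W_T/K_T\to W/K$ is injective.
\item $W/K$ is a non-elementary hyperbolic group.
\item $K$ is invariant under every automorphism of $L$.
\end{enumerate}
}

\medskip

The essential point is (3). Without it, hyperbolic quotients are easy to find, since $W$ splits as an amalgam and one can make the vertex groups finite. Such a splitting singles out one generator, whereas we need a quotient of $W\rtimes F$ for a group $F$ which permutes the generators transitively.

\subsection{Hyperbolic groups of slow growth}
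Our main result is the following.

\medskip

\noindent{\bf Theorem \ref{t:growth}}
{\em For every $\epsilon>0$ there is a non-elementary hyperbolic group $G$, with a generating set $\Sigma$ of at most six elements, so that $e(G,\Sigma)<1+\epsilon$.}

\medskip

Slow growth is usually obtained from wreath products over the first Grigorchuk group. A wreath product contains many infinite normal-looking pieces which commute with one another, and this is incompatible with hyperbolicity. In Section \ref{s:balls} we replace the base of the wreath product by an {\em irreducible} right-angled Coxeter group, in such a way that no word of moderate length can detect a pair of non-commuting generators. Theorem \ref{t:fill} then supplies a hyperbolic quotient, and passing to a quotient can only lower the growth rate.

Theorem \ref{t:growth} and its proof have the following consequences (Section \ref{s:growth}).
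\begin{enumerate}
\item Every non-elementary hyperbolic group has non-elementary hyperbolic quotients $Q$ with $e(Q)$ arbitrarily close to $1$.
\item In the space of marked groups, some limit of non-elementary hyperbolic groups has intermediate growth.
\item There are an acylindrically hyperbolic group and a lacunary hyperbolic group which have property (T) and exponential growth, but not uniform exponential growth.
\end{enumerate}

We finish the introduction with some remarks on earlier work and on the limits of the method.

\begin{remark}
When $L$ has no edges, Theorem \ref{t:fill} is close to the construction of simplices of finite groups by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}; see also \cite{ABJLMS}. We take from those papers the use of retractions, and of systolic complexes to prove hyperbolicity. The chains of Subsection \ref{ss:chains} are adapted from Otto's construction of finite groups without short cycles of cosets \cite{Otto}. A pair of commuting generators creates a cycle of length four, so these constructions do not apply directly when $L$ has edges. We get around this by unfolding along one generator at a time, and the main new step is Lemma \ref{l:intersect}.

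Fillings along commuting subgroups have also been studied for mapping class groups \cite{DHS,BHMS}. There the existence of hyperbolic quotients in general is proved under a residual finiteness hypothesis. We need no such hypothesis.
\end{remark}

\begin{remark}
The growth estimate in Part 2 rests on a theorem of Bartholdi and Erschler \cite{BE}. The device of placing generators far apart in a Schreier graph, so that short words cannot see them interact, comes from \cite{KP,BE2}. The deduction of an acylindrically hyperbolic group of non-uniform growth from a statement like Theorem \ref{t:growth} is due to Minasyan and Osin \cite{MO}.
\end{remark}

\begin{remark}
Unlike \cite{GM,Osin}, we do not prove that {\em all} sufficiently long fillings are hyperbolic. Each $K_T$ is chosen after the kernels for the proper subsets of $T$, and depends on them.
\end{remark}

\begin{remark}
Torsion is essential to our construction. Theorem \ref{t:growth} says nothing about a uniform bound for torsion-free hyperbolic groups; see Question \ref{q:tf}.
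\end{remark}

\section{Preliminaries}

\subsection{Growth}\label{ss:growth}
The function $v_{G,\Sigma}$ is submultiplicative, so
\begin{equation}\label{e:submult}
e(G,\Sigma)\le v_{G,\Sigma}(r)^{1/r}\quad\text{for every } r\geq 1.
\end{equation}
Neither $v_{G,\Sigma}$ nor $e(G,\Sigma)$ increases when $(G,\Sigma)$ is replaced by a quotient.

The {\em first Grigorchuk group} $\Grig$ is generated by four involutions $a,b,c,d$. It acts on the left on the rooted binary tree, and hence on finite and infinite sequences of zeros and ones. We use the following standard facts \cite{Grigorchuk}.
\begin{itemize}
\item $\Grig$ is transitive on $X_n=\{0,1\}^n$ for each $n$.
\item The generator $a$ changes the first letter of every sequence, and $b,c,d$ fix the sequence $\xi=111\cdots$.
\item Each generator changes at most one letter of any sequence. Thus every point of the orbit $X=\Grig\xi$ has only finitely many zeros.
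\end{itemize}

\begin{theorem}[Bartholdi--Erschler \cite{BE}]\label{t:BE}
Let $\Lambda=\big(\bigoplus_X\Z/2\big)\rtimes\Grig$, generated by $a,b,c,d$ and the nontrivial element $\ell$ of the summand indexed by $\xi$. There are constants $0<\alpha<1$ and $C_0$ so that the growth function of $\Lambda$ satisfies $v_\Lambda(r)\le\exp(C_0r^\alpha)$ for all $r\geq 1$.
\end{theorem}

\subsection{Right-angled Coxeter groups}\label{ss:racg}
Let $L$ be a finite simplicial graph with vertex set $S$. The {\em right-angled Coxeter group} with defining graph $L$ is
\[ W=\langle S\mid s^2 \text{ for } s\in S,\ [s,t]\text{ for } s,t \text{ adjacent in } L\rangle. \]
We write $\lk(s)$ for the set of neighbors of $s$ in $L$. The {\em diagram} of $T\subseteq S$ is the graph on $T$ in which distinct vertices are joined when they are {\em not} adjacent in $L$. The group $W$ is {\em irreducible} if the diagram of $S$ is connected.

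For $T\subseteq S$, the {\em special subgroup} $W_T$ is the subgroup generated by $T$. Killing the generators outside $T$ defines a retraction $\rho_T\co W\to W_T$. These retractions satisfy $\rho_T\rho_{T'}=\rho_{T\cap T'}$, and they show that $W_T$ is the right-angled Coxeter group defined by the full subgraph on $T$.

\subsection{Systolic complexes and nerves}
A {\em diagonal} of an embedded cycle in a graph is an edge joining two non-consecutive vertices of the cycle.

\begin{theorem}\label{t:systolic}
Let $\mc{N}$ be a connected, simply connected, locally finite flag simplicial complex in which every embedded cycle of length $4$, $5$ or $6$ has a diagonal.
\begin{enumerate}
\item The $1$-skeleton of $\mc{N}$ is Gromov hyperbolic.
\item Any finite group acting simplicially on $\mc{N}$ preserves a simplex.
\end{enumerate}
\end{theorem}

Such a complex is $7$-systolic. Statement (1) is \cite[Theorem 2.1]{JS}, and (2) is a special case of the fixed point theorem of Chepoi and Osajda \cite{CO}.

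\begin{theorem}[Abels--Holz {\cite[Theorem 2.4]{AH}}]\label{t:AH}
Suppose that a group $G$ is the free product of a family of subgroups, amalgamated along their pairwise intersections. Then the nerve of the covering of $G$ by the left cosets of these subgroups is connected and simply connected.
\end{theorem}

\part{Dehn filling in right-angled Coxeter groups}

\section{Systems of finite quotients}\label{s:systems}
Throughout Part 1 we fix $L$, $S$ and $W$ as in Subsection \ref{ss:racg}. We abbreviate $T\sm\{s\}$ to $T\sm s$. In this section we describe the property which the filling kernels should have. We construct them in Section \ref{s:construct}.

\subsection{Systems}

\begin{definition}
Let $T\subseteq S$. A {\em system on $T$} is a choice of finite index subgroup $K_{T'}\unlhd W_{T'}$ for each $T'\subseteq T$, so that $K_{T'}=\{1\}$ if $|T'|\le 1$, and
\[ K_{T''}\le K_{T'}\quad\text{and}\quad \rho_{T''}(K_{T'})\le K_{T''}\qquad\text{whenever } T''\subseteq T'. \]
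We write $\Phi_{T'}=W_{T'}/K_{T'}$.
\end{definition}

\begin{observation}
For $T'\subseteq T$, the map $\Phi_{T'}\to\Phi_T$ is injective, and $\rho_{T'}$ descends to a retraction $\Phi_T\to\Phi_{T'}$, for which we use the same name. We regard $\Phi_{T'}$ as a subgroup of $\Phi_T$. Then
\[ \rho_{T'}(\Phi_{T''})=\Phi_{T'\cap T''}=\Phi_{T'}\cap\Phi_{T''}. \]
\end{observation}

\subsection{Unfolding along a generator}
Fix a system on $T$ and a generator $s\in T$. The conjugates of $s$ by elements of $\Phi_{T\sm s}$ generate the kernel of $\rho_{T\sm s}\co\Phi_T\to\Phi_{T\sm s}$. We will study this kernel as a quotient of a free product, in which no commutation relations remain.

\begin{definition}
Let $\Omega(T,s)=\Phi_{T\sm s}/\Phi_{T\cap\lk(s)}$, and let $o\in\Omega(T,s)$ be the trivial coset. Let $U(T,s)$ be the free product of groups of order two, with one generator for each element of $\Omega(T,s)$. The group $\Phi_{T\sm s}$ permutes these generators, and we set
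\[ G(T,s)=U(T,s)\rtimes\Phi_{T\sm s}. \]
\end{definition}

Comparing presentations gives an isomorphism
\[ W_T/\llangle K_{T\sm s}\rrangle\cong G(T,s),\]
under which $gsg^{-1}$ corresponds to the generator $go$, for $g\in\Phi_{T\sm s}$. Thus $W_T\to\Phi_T$ factors through $G(T,s)$.

For any $R\subseteq\Omega(T,s)$, let $U_R\le U(T,s)$ be the subgroup generated by $R$, and let $N_R$ be its image in $\Phi_T$. In particular $N_\emptyset=\{1\}$. We have $gN_Rg^{-1}=N_{gR}$ for $g\in\Phi_{T\sm s}$.

Now suppose that $s\in T'\subseteq T$. Since $\Phi_{T'\sm s}\cap\Phi_{T\cap\lk(s)}=\Phi_{T'\cap\lk(s)}$, we may identify $\Omega(T',s)$ with the subset $\Phi_{T'\sm s}\,o$ of $\Omega(T,s)$. Then $G(T',s)$ is a subgroup of $G(T,s)$, and is the image of $W_{T'}$. The image of $K_{T'}$ in $G(T,s)$ is the kernel of $U(T',s)\to\Phi_{T'}$, and
\begin{equation}\label{e:kernel}
N_{\Omega(T',s)}=\Phi_{T'}\cap\ker\rho_{T\sm s}.
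\end{equation}

\begin{definition}
A {\em residue of type $T'$} in $\Omega(T,s)$ is a subset of the form $g\,\Omega(T',s)$, where $g\in\Phi_{T\sm s}$ and $s\in T'\subseteq T$. The empty set also counts as a residue. A residue is {\em proper} if it is empty or has some type $T'\neq T$.
\end{definition}

A residue may have several types, and a proper residue may happen to be all of $\Omega(T,s)$. A residue which is not proper is certainly all of $\Omega(T,s)$. Singletons are residues of type $\{s\}$.

\begin{observation}\label{o:lower}
If $R$ is contained in a residue of type $T'\neq T$, then $U_R$ is conjugate into $U(T',s)$ by an element of $\Phi_{T\sm s}$. The kernel of $U_R\to N_R$ is therefore determined by the subgroups $K_{T'}$ with $T'\subsetneq T$. It does not depend on $K_T$.
\end{observation}

\subsection{Chains}\label{ss:chains}

\begin{definition}\label{d:chain}
A {\em chain} in $\Omega(T,s)$ consists of proper residues $R_1,\ldots,R_m$, with $1\le m\le 6$, and elements $g_i\in N_{R_i}$ for $1\le i<m$. Writing $I_i=R_i\cap R_{i+1}$, we require that
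\begin{equation}\label{e:chain}
g_i\notin N_{I_{i-1}}N_{I_i}\qquad\text{for } 1<i<m.
\end{equation}
The {\em realization} of the chain is the finite set $Y$ obtained from the disjoint union of the {\em layers} $N_{R_i}\times\{i\}$ by identifying
\[ (g_ih,i)\sim(h,i+1)\qquad\text{for all } h\in N_{I_i},\ 1\le i<m. \]
\end{definition}

The $i$th layer is glued to the previous one along $N_{I_{i-1}}$, and to the next along $g_iN_{I_i}$. Condition \eqref{e:chain} says that these two {\em gluing sets} are disjoint. So each point of $Y$ has either one representative, or two representatives in consecutive layers.

We let $U(T,s)$ act on $Y$ on the right, as follows. Let $\omega\in\Omega(T,s)$. If a point has a representative $(g,i)$ with $\omega\in R_i$, then $\omega$ sends it to $(g\omega,i)$. Otherwise $\omega$ fixes it. If two representatives qualify, then $\omega$ lies in the relevant $I_i$, and the two rules agree. Each $\omega$ acts with order at most two, so this defines an action.

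\begin{definition}
The system is {\em acyclic at $T$} if, for every $s\in T$, the kernel of $U(T,s)\to\Phi_T$ acts trivially on the realization of every chain in $\Omega(T,s)$.
\end{definition}

\begin{lemma}\label{l:cycles}
Suppose that the system is acyclic at $T$, and let $s\in T$.
\begin{enumerate}
\item If $R$ and $R'$ are residues in $\Omega(T,s)$, then $N_R\cap N_{R'}=N_{R\cap R'}$.
\item Let $R_1,\ldots,R_m$ be proper residues, where $3\le m\le 6$, and let $g_i\in N_{R_i}$ satisfy $g_1\cdots g_m=1$. Then
\[ g_i\in N_{R_{i-1}\cap R_i}N_{R_i\cap R_{i+1}}\qquad\text{for some } 1<i<m. \]
\item If $R\subseteq\Omega(T,s)$ and $\omega\in\Omega(T,s)\sm R$, then the image of $\omega$ in $\Phi_T$ does not lie in $N_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
By hypothesis, $N_{\Omega(T,s)}$ acts on the realization of every chain.

Suppose that (2) fails. Then the $R_i$ and $g_1,\ldots,g_{m-1}$ form a chain. The element $g_1$ is a word in $R_1$, so it sends $(1,1)$ to $(g_1,1)\sim(1,2)$. Continuing in this way, $g_1\cdots g_m$ sends $(1,1)$ to $(g_m,m)$. These are different points because $m\geq 3$, which contradicts $g_1\cdots g_m=1$.

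For (1) we may assume that both residues are proper. Let $g\in N_R\cap N_{R'}$, and consider the chain $R,R'$ with $g_1=g$. The product $gg^{-1}$ sends $(1,1)$ to $(g^{-1},2)$, so these points are identified. Hence $1\in gN_{R\cap R'}$. The other inclusion is clear.

Statement (3) is clear if $|T|=1$. Otherwise $\{\omega\}$ is a proper residue, and we consider the chain consisting of this residue alone. Its realization has two points. They are exchanged by $\omega$ and fixed by every other generator.
\end{proof}

\section{Constructing the filling kernels}\label{s:construct}
We will choose the $K_T$ by induction on $|T|$, making each one small enough to act trivially on all realizations of chains. The danger is that this might force us to shrink a kernel chosen earlier. To rule this out we need to know how residues intersect.

\subsection{Intersections of residues}

\begin{lemma}\label{l:intersect}
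Suppose that a system on $T$ is acyclic at every proper subset of $T$. Let $s\in T_1\subseteq T$, and let $R$ be a residue in $\Omega(T,s)$. Then $R\cap\Omega(T_1,s)$ is a residue in $\Omega(T_1,s)$.

In particular, the intersection of two residues in $\Omega(T,s)$ is a residue.
\end{lemma}
\begin{proof}
The second assertion follows from the first by translating. We prove the first by induction on $|T|$ and, for fixed $T$, by induction on $|T_1|$. Put $C=T\cap\lk(s)$ and $B_1=T_1\sm s$. It suffices to show that one of the following holds.
\begin{enumerate}
\item[(i)] $R\cap\Omega(T_1,s)$ is empty or equal to $\Omega(T_1,s)$.
\item[(ii)] $R\cap\Omega(T_1,s)\subseteq b\,\Omega(T_0,s)$ for some $b\in\Phi_{B_1}$ and some $T_0$ with $s\in T_0\subsetneq T_1$.
\end{enumerate}
Indeed, in case (ii) we may apply the inductive hypothesis to $b^{-1}R$ and $T_0$. Neither statement is affected by translating $R$ by an element of $\Phi_{B_1}$. So we assume that $o\in R$. If $B_1\subseteq C$, then $\Omega(T_1,s)=\{o\}$ and (i) holds, so we also assume that $B_1\not\subseteq C$.

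\smallskip
\noindent{\bf Step 1: Normalizing $R$.}
Since $o\in R$, we have $R=c\,\Omega(T_2,s)$ for some $T_2$ and some $c\in\Phi_C$. Put $B_2=T_2\sm s$. Translating $R$ by $\rho_{B_1}(c)^{-1}\in\Phi_{B_1\cap C}$, we arrange that $\rho_{B_1}(c)=1$. Next we replace $c$ by $c\,\rho_{B_2}(c)^{-1}$. This changes neither $R$ nor $\rho_{B_1}(c)$, so now
\[ c\in\Phi_C,\qquad \rho_{B_1}(c)=\rho_{B_2}(c)=1. \]
Let
\[ J=\{g\in\Phi_{B_1}\mid go\in R\}=\Phi_{B_1}\cap c\,\Phi_{B_2}\Phi_C. \]
Applying $\rho_{B_1}$ shows that $J\subseteq\Phi_{B_1\cap B_2}\Phi_{B_1\cap C}$. If $B_1\not\subseteq B_2$, then (ii) holds with $b=1$ and $T_0=T_1\cap T_2$. We therefore assume that $B_1\subseteq B_2$. In this case
\begin{equation}\label{e:J}
J=\{g\in\Phi_{B_1}\mid g^{-1}cg\in\Phi_C\}.
\end{equation}
To see this, suppose that $g=cg_2c'$, with $g\in\Phi_{B_1}$, $g_2\in\Phi_{B_2}$ and $c'\in\Phi_C$. Applying $\rho_{B_2}$ gives $g=g_2\rho_{B_2}(c')$. Hence $g=cg\,\rho_{B_2}(c')^{-1}c'$, and so $g^{-1}cg\in\Phi_C$. Conversely, if $g^{-1}cg\in\Phi_C$, then $g=cg(g^{-1}cg)^{-1}\in c\,\Phi_{B_2}\Phi_C$.

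\smallskip
\noindent{\bf Step 2: Choosing a second generator.}
Let $D$ be the set of generators in $T\sm T_1$ which are adjacent in $L$ to every element of $B_1$. If $c\in\Phi_D$, then $J=\Phi_{B_1}$ by \eqref{e:J}, and (i) holds. Suppose that $c\notin\Phi_D$.

We have $\Phi_{B_1\cup D}=\Phi_{B_1}\times\Phi_D$ and $\rho_{B_1}(c)=1$, so $\rho_{B_1\cup D}(c)\in\Phi_D$. Choose $E$ maximal subject to
\[ B_1\cup D\subseteq E\subseteq T\sm s\qquad\text{and}\qquad \rho_E(c)\in\Phi_D. \]
Then $E\neq T\sm s$. Pick $x\in (T\sm s)\sm E$, and put
\[ E'=E\cup\{x\},\qquad u=\rho_{E'}(c)\,\rho_E(c)^{-1}. \]
By the maximality of $E$ we have $u\neq 1$. Also $u\in\Phi_{C\cap E'}$ and $\rho_E(u)=1$, which forces $x\in C$.

\smallskip
\noindent{\bf Step 3: Unfolding along $x$.}
Consider the residue $P=\Omega(C\cap E',x)$ in $\Omega(E',x)$. Let $g\in J$. Since $g$ commutes with $\rho_E(c)\in\Phi_D$, we have
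\[ g^{-1}ug=\rho_{E'}(g^{-1}cg)\,\rho_E(c)^{-1}. \]
This element lies in $\Phi_{C\cap E'}$ by \eqref{e:J}, and it lies in $\ker\rho_E$. By \eqref{e:kernel} it belongs to $N_P$. Therefore
\[ u\in N_{gP}\qquad\text{for every } g\in J. \]
The set $E'$ is a proper subset of $T$. So the system is acyclic at $E'$, and by induction on $|T|$ intersections of residues in $\Omega(E',x)$ are residues. Repeated use of Lemma \ref{l:cycles}(1) shows that $u\in N_{P_0}$, where $P_0=\bigcap_{g\in J}gP$. As $u\neq 1$, the set $P_0$ is nonempty.

Because $1\in J$, a point of $P_0$ lies in $P$, and so is a coset $c_0\Phi_{E\cap\lk(x)}$ with $c_0\in\Phi_{C\cap E}$. For any $g\in J$ this point also lies in $gP$, which means that
\[ g\in c_0\,\Phi_{E\cap\lk(x)}\,\Phi_{C\cap E}. \]
Applying $\rho_{B_1}$, we find that
\[ J\subseteq \rho_{B_1}(c_0)\,\Phi_{B_1\cap\lk(x)}\,\Phi_{B_1\cap C}. \]
Finally $x\notin T_1\cup D$, so $B_1\cap\lk(x)\neq B_1$. Thus (ii) holds with $b=\rho_{B_1}(c_0)$ and $T_0=\{s\}\cup(B_1\cap\lk(x))$.
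\end{proof}

\subsection{The induction}
Fix an integer $q\geq 2$. For $T\subseteq S$, let $V_T$ be the intersection of all subgroups of $W_T$ of index at most $q$. This is a normal subgroup of finite index, and it is trivial if $|T|\le 1$. Any homomorphism $W_T\to W_{T'}$ sends $V_T$ into $V_{T'}$.

\begin{proposition}\label{p:exist}
There is a system on $S$ which is acyclic at every subset of $S$, and which satisfies $K_T\le V_T$ and $\phi(K_T)=K_{\phi(T)}$ for all $T\subseteq S$ and all automorphisms $\phi$ of $L$.
\end{proposition}
\begin{proof}
We define $K_T$ by induction on $|T|$. No choices are made, so the invariance under automorphisms will be automatic. If $|T|\le 1$, let $K_T=\{1\}$. Acyclicity holds in this case because the only proper residue is empty.

Suppose that $|T|\geq 2$, and that $K_{T'}$ has been defined for all $T'\subsetneq T$. As a first approximation, let
\[ K_T^0=\{g\in V_T\mid \rho_{T'}(g)\in K_{T'}\text{ for all } T'\subsetneq T\}. \]
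This is a finite index normal subgroup of $W_T$. It contains each $K_{T''}$ with $T''\subsetneq T$, since $K_{T''}\le V_{T''}\le V_T$ and $\rho_{T'}(K_{T''})\le K_{T'\cap T''}\le K_{T'}$. We therefore have a system on $T$, which is acyclic at every proper subset of $T$. We use it to define chains.

For $s\in T$, let $Z_s$ be the subgroup of $U(T,s)$ which acts trivially on the realizations of all chains in $\Omega(T,s)$. There are finitely many chains, and they are permuted by $\Phi_{T\sm s}$. Hence $Z_s$ is a finite index normal subgroup of $G(T,s)$. Define
\[ K_T=\{g\in K_T^0\mid \text{the image of $g$ in $G(T,s)$ lies in $Z_s$ for all } s\in T\}. \]

\begin{claim}\label{c:stable}
If $T'\subsetneq T$, then $K_{T'}\le K_T$.
\end{claim}

Given the claim, replacing $K_T^0$ by $K_T$ yields a new system on $T$. By Observation \ref{o:lower}, it has the same chains and realizations as the old one. The kernel of $U(T,s)\to\Phi_T$ is now the image of $K_T$, which lies in $Z_s$. So the new system is acyclic at $T$, and the induction is complete.

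\begin{proof}[Proof of Claim \ref{c:stable}]
Fix $s\in T$. If $s\notin T'$, then $K_{T'}$ has trivial image in $G(T,s)$. So suppose that $s\in T'$, and put $R^*=\Omega(T',s)$. The image of $K_{T'}$ is the kernel of $U_{R^*}\to N_{R^*}$. We must show that this kernel acts trivially on the realization $Y$ of any chain in $\Omega(T,s)$. We do this one $U_{R^*}$-orbit at a time.

With the notation of Definition \ref{d:chain}, put
\[ R_i^*=R_i\cap R^*,\qquad I_i^*=I_i\cap R^*=R_i^*\cap R_{i+1}^*. \]
By Lemma \ref{l:intersect}, each $R_i^*$ is a residue in $\Omega(T',s)$. Suppose that $R_i=g\,\Omega(T_i,s)$ with $T_i\neq T$. The same lemma shows that $g^{-1}R_i^*$, $g^{-1}I_{i-1}$ and $g^{-1}I_i$ are residues in $\Omega(T_i,s)$. The system is acyclic at $T_i$, so Lemma \ref{l:cycles}(1) gives
\begin{equation}\label{e:pieces}
N_{R_i^*}\cap N_{I_{i-1}}=N_{I_{i-1}^*}\qquad\text{and}\qquad N_{R_i^*}\cap N_{I_i}=N_{I_i^*}.
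\end{equation}
These equations hold trivially if $R_i$ is empty.

Call a left coset of $N_{R_i^*}$ in the $i$th layer a {\em piece}. By \eqref{e:pieces}, a piece meets each gluing set of its layer either not at all, or in a single coset of $N_{I_{i-1}^*}$ or $N_{I_i^*}$ respectively. Hence a piece is glued to at most one piece in the previous layer and at most one in the next. It follows that an orbit $O$ of $U_{R^*}$ is a union of pieces $Y_j,\ldots,Y_k$ in consecutive layers. Each $Y_i$ with $i<k$ is glued to $Y_{i+1}$ along one coset of $N_{I_i^*}$, and the two cosets along which a piece is glued are disjoint. There are two cases.

{\bf Case 1:} $R_i^*=R^*$ for some $j\le i\le k$. If $i<k$, then $I_i^*=R_{i+1}^*$, so all of $Y_{i+1}$ is glued into $Y_i$. This leaves no room in $Y_{i+1}$ for a second gluing coset, so $k=i+1$. The same applies on the other side. Thus $O=Y_i$, on which $U_{R^*}$ acts through right multiplication by $N_{R^*}$.

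{\bf Case 2:} $R_i^*\neq R^*$ for all $j\le i\le k$. Then $R_j^*,\ldots,R_k^*$ are proper residues in $\Omega(T',s)$. Choose a base point in $Y_j$. For $j<i\le k$, choose a base point for $Y_i$ in the coset along which it is glued to $Y_{i-1}$. Use these points to identify each $Y_i$ with $N_{R_i^*}$ by a left translation. This identifies $O$, as a $U_{R^*}$-set, with the realization of a chain in $\Omega(T',s)$; condition \eqref{e:chain} holds because the gluing cosets are disjoint. The system is acyclic at $T'$, so again $U_{R^*}$ acts through $N_{R^*}$.
\end{proof}
This finishes the proof of Proposition \ref{p:exist}.
\end{proof}

\section{Hyperbolicity of the quotient}\label{s:hyp}

\begin{theorem}\label{t:fill}
Let $W$ be an irreducible right-angled Coxeter group whose defining graph $L$ has vertex set $S$, with $|S|\ge 3$. Let $W'\le W$ have finite index. There are finite index subgroups $K_T\unlhd W_T$, one for each $T\subsetneq S$, whose normal closure $K$ lies in $W'$ and has the following properties.
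\begin{enumerate}
\item Each natural map $W_T/K_T\to W/K$ is injective.
\item $W/K$ is a non-elementary hyperbolic group.
\item $K$ is invariant under every automorphism of $L$.
\end{enumerate}
\end{theorem}

The proof occupies this section. Take the system from Proposition \ref{p:exist}, with $q\geq 2$ at least the index of $W'$. Let $K$ be the normal closure of the $K_T$ for $T\subsetneq S$, and put $\Gamma=W/K$. Then $K\le K_S\le V_S\le W'$, and (3) holds. Since $\Gamma$ maps onto $\Phi_S$, which contains each $\Phi_T$, so does (1). It remains to prove (2).

\subsection{A systolic complex}
Fix $s\in S$, and write $\Omega=\Omega(S,s)$. The group $\Gamma$ is the quotient of $G(S,s)$ by the normal closure of the images of the $K_T$ with $s\in T\subsetneq S$. The conjugates of these images under $\Phi_{S\sm s}$ are the kernels of the maps $U_R\to N_R$, for the nonempty proper residues $R$. Therefore
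\[ \Gamma=\Gamma_0\rtimes\Phi_{S\sm s},\qquad
\Gamma_0=U(S,s)\big/\llangle\, \ker(U_R\to N_R)\mid R\text{ a proper residue}\,\rrangle. \]
For a proper residue $R$, the subgroup of $\Gamma_0$ generated by $R$ maps isomorphically to $N_R\le\Phi_S$, and we denote it also by $N_R$. By Lemma \ref{l:cycles}(3), different residues give different subgroups.

Let $\mc{N}$ be the flag complex whose vertices are the left cosets in $\Gamma_0$ of the subgroups $N_R$, for nonempty proper residues $R$. Two cosets span an edge if they intersect.

\begin{proposition}\label{p:systolic}
The complex $\mc{N}$ satisfies the hypotheses of Theorem \ref{t:systolic}, and $\Gamma$ is hyperbolic.
\end{proposition}
\begin{proof}
There are finitely many subgroups $N_R$, and each is finite. So $\mc{N}$ is locally finite, and $\Gamma_0$ acts on it properly and cocompactly.

Each generator $\omega$ of $\Gamma_0$ lies in the proper residue $\{\omega\}$, and each defining relator is a word in a single proper residue. Hence $\Gamma_0$ is the free product of the $N_R$ amalgamated along their intersections. By Theorem \ref{t:AH}, the nerve of the covering by cosets is connected and simply connected. This nerve is a subcomplex of $\mc{N}$ with the same $1$-skeleton, so $\mc{N}$ is also connected and simply connected.

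Let $Q_1,\ldots,Q_m$ be an embedded cycle in $\mc{N}$ with $4\le m\le 6$, where $Q_i$ is a coset of $N_{R_i}$. Choose $p_i\in Q_i\cap Q_{i+1}$, with indices taken modulo $m$, and put $g_i=p_{i-1}^{-1}p_i\in N_{R_i}$. Then $g_1\cdots g_m=1$ in $\Gamma_0$, and hence in $\Phi_S$. By Lemma \ref{l:cycles}(2), for some $1<i<m$ we have
\[ g_i=hh'\qquad\text{with } h\in N_{R_{i-1}\cap R_i},\quad h'\in N_{R_i\cap R_{i+1}}. \]
This is an equation in $N_{R_i}$, so it also holds in $\Gamma_0$. The point $p_{i-1}h=p_i(h')^{-1}$ lies in both $Q_{i-1}$ and $Q_{i+1}$, and so the cycle has a diagonal.

By Theorem \ref{t:systolic}(1), the group $\Gamma_0$ is hyperbolic. It has finite index in $\Gamma$.
\end{proof}

\subsection{The quotient is non-elementary}
Irreducibility enters only through the next lemma.

\begin{lemma}\label{l:notall}
Let $t\in T'\subseteq T\subseteq S$, and suppose that $\Omega(T',t)=\Omega(T,t)$. Then $T'$ contains the component of $t$ in the diagram of $T$.
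\end{lemma}
\begin{proof}
Suppose not. Among all counterexamples $(T,T',t)$, choose one with a path $t=x_0,x_1,\ldots,x_k=x$ in the diagram of $T$ so that $x\notin T'$ and $k$ is as small as possible. Put $B=\{x_1,\ldots,x_k\}$. The path is a shortest one, so $B\cap\lk(t)=B\sm x_1$. The hypothesis says that $\Phi_{T\sm t}=\Phi_{T'\sm t}\Phi_{T\cap\lk(t)}$. Applying $\rho_B$ gives
\[ \Phi_B=\Phi_{B\sm x}\,\Phi_{B\sm x_1}. \]
If $k=1$, this says that $\Phi_{\{x\}}$ is trivial, which is false.

Suppose that $k\geq 2$. Let $g\in\Phi_B$ lie in $\ker\rho_{B\sm x}$, and write $g=hh'$ with $h\in\Phi_{B\sm x}$ and $h'\in\Phi_{B\sm x_1}$. Then $h=\rho_{B\sm x}(h')^{-1}\in\Phi_{B\sm x_1}$, so $g\in\Phi_{B\sm x_1}$. By \eqref{e:kernel}, this shows that $N_{\Omega(B,x)}=N_{\Omega(B\sm x_1,x)}$. Lemma \ref{l:cycles}(3) now gives $\Omega(B\sm x_1,x)=\Omega(B,x)$. But $x$ is joined to $x_1$ by a path of length $k-1$ in the diagram of $B$, which contradicts the choice of $k$.
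\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fill}]
By Proposition \ref{p:systolic}, we need only show that $\Gamma$ is not virtually cyclic.

Suppose first that $\Gamma_0$ is finite. By Theorem \ref{t:systolic}(2), it preserves a simplex of $\mc{N}$. Some vertex of this simplex is a coset of $N_R$, for a nonempty proper residue $R$. Then all cosets of $N_R$ are vertices of the simplex, so any two of them intersect. This means that $N_R=\Gamma_0$, and Lemma \ref{l:cycles}(3) gives $R=\Omega$. Translating $R$, we find that $\Omega(T,s)=\Omega(S,s)$ for some $T\subsetneq S$. Since the diagram of $S$ is connected, this contradicts Lemma \ref{l:notall}.

Thus $\Gamma$ is infinite. If it were virtually cyclic, it would map onto $\Z$ or onto the infinite dihedral group. Since $|S|\geq 3$, any two elements of $S$ generate a finite subgroup of $\Gamma$. Their images would therefore be equal whenever both were nontrivial. The image of $\Gamma$ would then have order at most two, a contradiction.
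\end{proof}

\part{Growth of hyperbolic groups}

\section{Coxeter groups with small balls}\label{s:balls}
We keep the notation of Subsection \ref{ss:growth}. Let $n\geq 2$. Let $\pi\co X\to X_n$ truncate a sequence to its first $n$ letters, and let $\iota\co X_n\to X_n$ change the last letter. Both maps commute with the action of $\Grig$. (For $\iota$, note that a tree automorphism sends sibling vertices to sibling vertices.) Put
\[ \xi_n=\pi(\xi)=1\cdots11,\qquad \zeta_n=\iota(\xi_n)=1\cdots10. \]
Both points are fixed by $b$, $c$ and $d$.

\begin{definition}
Let $L_n$ be the graph with vertex set $S_n=X_n\times X_n$, in which $(x,y)$ and $(x',y')$ are adjacent when $x\neq x'$ and $y\neq y'$. Let $W_n$ be the right-angled Coxeter group defined by $L_n$, and write $t_{x,y}$ for the generator corresponding to $(x,y)$.
\end{definition}

Two vertices are joined in the diagram when they share a coordinate, so $W_n$ is irreducible. The group $\Sym(X_n)\times\Sym(X_n)$ acts on $L_n$, and hence on $W_n$. For $g\in\Grig$, let $\bar g$ be the element of this group which acts as $g$ on both coordinates. Let $\gamma$ act as the transposition $(\zeta_n\ \ a\zeta_n)$ on the first coordinate, and trivially on the second.

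\begin{definition}
Let $F_n=\langle\bar a,\bar b,\bar c,\bar d,\gamma\rangle$ and $H_n=W_n\rtimes F_n$. Let
\[ \Sigma_n=\{\bar a,\bar b,\bar c,\bar d,\gamma,t_{\xi_n,\xi_n}\}\subset H_n. \]
\end{definition}

\begin{lemma}\label{l:generates}
The set $\Sigma_n$ generates $H_n$.
\end{lemma}
\begin{proof}
The conjugate $\bar g\gamma\bar g^{-1}$ is the transposition $(g\zeta_n\ \ ga\zeta_n)$ of the first coordinate. Consider the graph on $X_n$ whose edges are the pairs $\{g\zeta_n,ga\zeta_n\}$. If $u\in\{a,b,c,d\}$, then $g\zeta_n$ and $gu\zeta_n$ are equal or adjacent in this graph. Since $\Grig$ is transitive on $X_n$, the graph is connected, and so $F_n$ contains $\Sym(X_n)\times\{1\}$. Also $F_n$ is transitive on the second coordinate. It is therefore transitive on $S_n$, and every $t_{x,y}$ is an $F_n$-conjugate of $t_{\xi_n,\xi_n}$.
\end{proof}

The generators $t_{x,x}$ commute with one another. The next result comes from the fact that a short word cannot reach any other generator of $W_n$.

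\begin{proposition}\label{p:balls}
There is a constant $C$ with the following property. For each $r\geq 2$ and all sufficiently large $n$,
\[ v_{H_n,\Sigma_n}(r)\le\exp(Cr^\alpha\log r), \]
where $\alpha<1$ is the constant from Theorem \ref{t:BE}.
\end{proposition}
\begin{proof}
Fix $r$, and put $V=v_\Lambda(5r+4)$. Let $w$ be a word of length $k\le r$ in $a,b,c,d$, with prefixes $w_0=1,w_1,\ldots,w_k=w$. Define
\[ E(w)=\{w_i\xi,\ w_ia\xi\mid 0\le i\le k\}\subset X. \]
For any $E_0\subseteq E(w)$, the element $(\mathbf{1}_{E_0},w)$ of $\Lambda$ has length at most $5r+4$. Indeed, it can be spelled by inserting $\ell$, or $a\ell a$, or both, after suitable prefixes of $w$. This has two consequences.
\begin{enumerate}
\item $|E(w)|\le\log_2V$.
\item As $w$ and $E_0\subseteq E(w)$ vary, there are at most $V$ possibilities for the set $E(w)$, and at most $V$ for the pair consisting of $E_0$ and the element of $\Grig$ represented by $w$.
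\end{enumerate}

The union of the sets $E(w)$ is finite, and each of its points has finitely many zeros. So for all large $n$, the $n$th letter of each of these points is $1$. For such $n$, the sets $\pi(E(w))$ and $\iota\pi(E(w))$ are disjoint.

Now take a word of length at most $r$ in $\Sigma_n$, representing $h\in H_n$. Let $w$ be the word in $a,b,c,d$ obtained by deleting the letters $\gamma$ and $t_{\xi_n,\xi_n}$ and removing the bars. Moving the barred letters to the right expresses $h\bar w^{-1}$ as a product of conjugates of $t_{\xi_n,\xi_n}$ and $\gamma$ by the elements $\bar w_i$. These conjugates are of two kinds:
\begin{itemize}
\item generators $t_{x,x}$ with $x\in\pi(E(w))$; and
\item transpositions of the first coordinate supported in $\iota\pi(E(w))$.
\end{itemize}
Those of the first kind are commuting involutions. Those of the second kind fix $\pi(E(w))$ pointwise, and so commute with those of the first kind. Hence
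\[ h=\Big(\prod_{x\in\pi(E_0)}t_{x,x}\Big)\,(\sigma,1)\,\bar w \]
for some $E_0\subseteq E(w)$ and some permutation $\sigma$ supported in $\iota\pi(E(w))$. By (1) and (2), there are at most $V^2\lfloor\log_2V\rfloor!$ such elements. Theorem \ref{t:BE} gives $\log V\le C_0(5r+4)^\alpha$, and the result follows.
\end{proof}

\section{Hyperbolic groups of slow growth}\label{s:growth}

\subsection{Proof of the main theorem}

\begin{theorem}\label{t:growth}
For every $\epsilon>0$ there is a non-elementary hyperbolic group $G$, with a generating set $\Sigma$ of at most six elements, so that $e(G,\Sigma)<1+\epsilon$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{t:fill} to $W_n$, obtaining a normal subgroup $K(n)$. It is invariant under $F_n$, so we may form
\[ G_n=(W_n/K(n))\rtimes F_n. \]
This group contains $W_n/K(n)$ with finite index, and so is non-elementary hyperbolic. It is a quotient of $H_n$, and by Lemma \ref{l:generates} it is generated by the image of $\Sigma_n$, which we again call $\Sigma_n$.

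Choose $r\geq 2$ so that $\exp(Cr^{\alpha-1}\log r)<1+\epsilon$. By \eqref{e:submult} and Proposition \ref{p:balls}, for all large $n$ we have
\[ e(G_n,\Sigma_n)\le v_{H_n,\Sigma_n}(r)^{1/r}<1+\epsilon. \qedhere \]
\end{proof}

\subsection{Consequences}
A group has {\em intermediate growth} if its growth is neither exponential nor bounded by a polynomial.

\begin{corollary}
In the space of marked groups on six generators, some limit of non-elementary hyperbolic groups has intermediate growth.
\end{corollary}
\begin{proof}
By compactness, a subsequence of $(G_n,\Sigma_n)$ converges to a marked group $(G_\infty,\Sigma)$. Proposition \ref{p:balls} gives $v_{G_\infty,\Sigma}(r)\le\exp(Cr^\alpha\log r)$ for all $r\geq 2$. If $G_\infty$ had polynomial growth, it would be virtually nilpotent \cite{Gromov}, and hence finitely presented. Some $G_n$ would then be a quotient of $G_\infty$, which is impossible.
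\end{proof}

The remaining corollaries use two results on common quotients. The first follows by applying \cite[Theorem 2]{Olshanskii} to a free product.

\begin{theorem}[Olshanskii]\label{t:common}
Let $A_1$ and $A_2$ be non-elementary hyperbolic groups without nontrivial finite normal subgroups, and let $M\subset A_1$ be finite. Then $A_1$ and $A_2$ have a common quotient $Q$ which is non-elementary hyperbolic and has no nontrivial finite normal subgroup, so that $A_1\to Q$ is injective on $M$.
\end{theorem}

\begin{theorem}[Minasyan--Osin {\cite[Theorem 1.1]{MO}}]\label{t:MO}
Any countable family of countable acylindrically hyperbolic groups has a common quotient which is finitely generated and acylindrically hyperbolic.
\end{theorem}

A non-elementary hyperbolic group $A$ has a maximal finite normal subgroup. We write $A^\circ$ for the quotient by this subgroup.

\begin{corollary}
Let $A$ be a non-elementary hyperbolic group and let $\epsilon>0$. Then $A$ has a non-elementary hyperbolic quotient $Q$ with $e(Q)<1+\epsilon$.
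\end{corollary}
\begin{proof}
Apply Theorem \ref{t:common} to $A^\circ$ and $G_n^\circ$, for large $n$.
\end{proof}

A finitely generated group is {\em lacunary hyperbolic} if one of its asymptotic cones is an $\mathbb{R}$-tree. By \cite[Theorem 1.1]{OOS}, this holds for the direct limit of a sequence of epimorphisms $Q_i\to Q_{i+1}$ provided that, with respect to the images of a fixed finite generating set, $Q_i$ is $\delta_i$-hyperbolic and $Q_i\to Q_{i+1}$ is injective on a ball of radius $r_i$, where $\delta_i/r_i\to 0$.

\begin{corollary}
There are an acylindrically hyperbolic group and a lacunary hyperbolic group, each of which has property (T) and exponential growth, but not uniform exponential growth.
\end{corollary}
\begin{proof}
Let $Q_1$ be a torsion-free non-elementary hyperbolic group with property (T), such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. Suppose that $Q$ is an infinite common quotient of $Q_1$ and all the $G_n$. Then $Q$ has property (T), so it is non-amenable and has exponential growth. On the other hand, $e(Q)\le\inf_n e(G_n,\Sigma_n)=1$.

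Theorem \ref{t:MO} provides such a $Q$ which is acylindrically hyperbolic. For a lacunary hyperbolic example, fix a finite generating set for $Q_1$, and suppose that $Q_i$ has been defined and is $\delta_i$-hyperbolic. By Theorem \ref{t:common}, there is a common quotient $Q_{i+1}$ of $Q_i$ and $G_{i+1}^\circ$ so that $Q_i\to Q_{i+1}$ is injective on the ball of radius $i(\delta_i+1)$. The direct limit of the $Q_i$ is lacunary hyperbolic. It is infinite, since a finite limit would be finitely presented and so equal to some $Q_i$.
\end{proof}

We end with two questions which our argument does not settle.

\begin{question}\label{q:tf}
Is there a constant $c>1$ so that $e(G)\geq c$ for every {\em torsion-free} non-elementary hyperbolic group $G$?
\end{question}

\begin{question}
Can a lacunary hyperbolic group have intermediate growth?
\end{question}

\end{document}
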